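\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{The limiting amplitude principle for the defocusing\\ cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the limiting amplitude principle for the undamped defocusing cubic Schr\"odinger equation in two and three dimensions, driven by a weak, localized, time-harmonic source that radiates. In three dimensions, every $H^1$ solution, of any size, converges locally to one outgoing solution of the nonlinear Helmholtz equation. In two dimensions, the same holds for solutions that start at or near rest. There the nonlinearity is long range, and the limiting wave carries a logarithmic phase correction. The proof rests on a relative energy that is dissipated because the emitted flow expands. It also shows that the limiting wave, cut off at a front moving with the group velocity, accounts for all but a vanishing fraction of the mass.
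\end{abstract}

\section{Introduction}

This paper concerns the long-time response of a nonlinear dispersive medium to a source that oscillates at a fixed frequency. The limiting amplitude principle asserts that, once transients have left, the medium oscillates at the frequency of the source, with an amplitude given by the outgoing solution of a Helmholtz equation. The principle explains why the Sommerfeld radiation condition is the physical one, and it is classical for linear equations \cite{TS,Mor62,Eidus}. It is also used in nonlinear settings. For instance, steady flows of Bose--Einstein condensates fed by a reservoir are computed by adding a localized source to the Gross--Pitaevskii equation and integrating in time \cite{PHRS}. Our goal is to justify the principle for the cubic equation in two and three dimensions.

\subsection*{Sources and outgoing waves}

We study the initial-value problem
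\begin{equation}\label{e:nls}
iu_t+\tfrac12\Delta u=|u|^2u+\eps f(x)e^{-it/2},\qquad u(\cdot,0)=u_0,\qquad x\in\R^d,\quad d\in\{2,3\},
\end{equation}
where $f$ is smooth with compact support and $\eps>0$ is small. Any driving frequency $\omega>0$ can be scaled to $\frac12$. The emitted waves then have wavenumber one and group velocity one. A solution $e^{-it/2}V(x)$ that is locked to the source satisfies the nonlinear Helmholtz equation
\begin{equation}\label{e:helm}
\tfrac12(\Delta+1)V=|V|^2V+\eps f .
\end{equation}
Write $x=r\theta$ with $r=|x|$. We call $V$ outgoing if $V_r-iV=o(r^{-(d-1)/2})$ as $r\to\infty$.

An outgoing wave with nonzero flux has size $\eps r^{-(d-1)/2}$, so it does not belong to $L^2$. It generates a potential $|V|^2$ of size $\eps^2r^{1-d}$. In the plane this is a Coulomb potential, and its effect on the phase of the wave is unbounded however small $\eps$ is.

\subsection*{Stability of the outgoing wave}

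Let us first describe what should happen. After the source is switched on, the wave $V$ should fill the ball $r\le t$, ending in a diffraction front of width $\sqrt t$. Perturbations should leave every bounded set, so that the solution settles down behind the front.

Several features make this picture hard to confirm. There is no damping, the forcing is not integrable in time, and the mass grows linearly. The energy that is conserved in the frame rotating with the source has no sign. Perturbations travel at every speed, including zero, and they can draw mass from the emitted wave. In the plane, the cubic term is moreover critical both for $V$ and for slow perturbations in $L^2$.

\subsection*{Main result}

The hypotheses in the next theorem are stated in \S\ref{s:hyp}. They require that $f\in C_c^\infty(\R^d)$ and, when $d=2$, that $\hat f$ does not vanish on the whole unit circle.

\begin{theorem}\label{t:main}
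Assume Hypothesis~\ref{h:f} and, if $d=2$, Hypothesis~\ref{h:rad}. There is an $\eps_0=\eps_0(f)>0$ such that the following holds for $0<\eps\le\eps_0$. Equation \eqref{e:helm} has a smooth outgoing solution $V$, and there is a continuous function $A$ on $S^{d-1}$ such that, as $r\to\infty$,
\begin{equation}\label{e:far}
V(r\theta)=\frac{\eps e^{ir}}{r^{(d-1)/2}}\times
\begin{cases}
A(\theta)\,e^{-i\eps^2|A(\theta)|^2\log r}+O(r^{-9/10}), & d=2,\\
A(\theta)+O(r^{-1}), & d=3.
\end{cases}
\end{equation}
Let $u_0\in H^1(\R^d)$ be arbitrary if $d=3$, and let $\|u_0\|_{H^1}\le\eps^{2/5}$ if $d=2$. Then, for every ball $B$ and every $\sigma<1$, the solution of \eqref{e:nls} satisfies
\begin{equation}\label{e:lap}
\lim_{t\to\infty}\|e^{it/2}u(t)-V\|_{H^\sigma(B)}=0,\qquad
\int_0^\infty\|e^{it/2}u(t)-V\|_{H^1(B)}^2\,dt<\infty .
\end{equation}
\end{theorem}

The classical formulation of the principle, with $u_0=0$, is thus valid in both dimensions. For $d=3$, the threshold $\eps_0$ does not depend on $u_0$, so the outgoing wave attracts all of $H^1$. The proof also describes the solution on the whole space.

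\begin{corollary}\label{c:global}
In the setting of Theorem~\ref{t:main}, we have, as $t\to\infty$,
\[
\big\|e^{it/2}u(t)-\mathbf 1_{\{r\le t\}}V\big\|_{L^2(\R^d)}^2=o(t),\qquad
\|u(t)\|^2_{L^2(\R^d)}=\eps^2t\int_{S^{d-1}}|A|^2\,d\theta+o(t).
\]
\end{corollary}

In the plane we have $A\not\equiv0$ by Proposition~\ref{p:V} below. The logarithmic phase in \eqref{e:far} is therefore part of the leading term of the time-dependent solution.

\subsection*{Earlier work, and outline of the proof}

For linear wave equations, the principle goes back to Tikhonov and Samarskii \cite{TS}. We refer to \cite{Mor62,Eidus} for the classical theory and to \cite{AGPP} for rates and a recent survey. The closest nonlinear results that we know in the literature are one-dimensional. Dudnikova \cite{Dud} proved the principle for a linear string coupled to a single nonlinear oscillator. For the cubic Schr\"odinger equation on a half-line with periodic boundary data, Lenells and Fokas identified the limiting Neumann value under the assumption that it is asymptotically periodic \cite{LF1}, and studied the problem perturbatively in the amplitude \cite{LF2}. Theorem~\ref{t:main} treats a nonintegrable equation whose nonlinearity acts everywhere, and it makes no assumption on the long-time behavior or on the spectrum of the linearization.

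The stationary equation has been studied mainly without a source. Guti\'errez \cite{Gut} constructed small solutions of the cubic equation in dimensions three and four; see \cite{EW,Man,CEW} for later developments. Gell-Redman, Hassell, Shapiro, and Zhang \cite{GHSZ,GHS} obtained solutions with precise far fields for nonlinearities of degree $q$ with $(q-1)(d-1)>4$. In the plane, the results of Ev\'equoz \cite{Ev} require degree at least five, while those of \cite{MMP} for low degree concern real radial standing waves. None of these works produces an outgoing wave for the planar cubic equation, or shows that a stationary wave is selected by the dynamics.

We construct $V$ in \S\ref{s:V} from the resolvent estimate of \cite{GHSZ}. As in the approach of Hayashi and Naumkin \cite{HN} to modified scattering, derivatives are allowed to grow slowly, while the amplitude is bounded by an ordinary differential equation.

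For the dynamics, we compare $e^{it/2}u$ with $W=\chi V$, where $\chi$ is a plateau whose edge has width $\sqrt t$ and moves with the group velocity. A plateau of this shape describes the wake of a source defect of a reaction-diffusion system in \cite{BNSZ}. For a length $R\ge1$, set
\begin{equation}\label{e:am}
a=(R^2+r^2)^{1/2},\qquad m=\frac xa,\qquad h=e^{it/2}u-W,\qquad n=|W+h|^2-|W|^2 .
\end{equation}
We define the relative potential energy $G$, the relative energy $H$, and the dissipation $\cD$ by
\begin{gather}
G=|W|^2|h|^2+\frac{n^2}2,\qquad
H=\int\Big(\frac12|(\nabla-im)h|^2+\frac{R^2}{2a^2}|h|^2+G\Big)dx,\label{e:H}\\
\cD=\int\Big(\frac{R^2}{a^3}|\nabla h|^2+\frac{|h|^2}{a^{2d-1}}+\frac Ga\Big)dx .\label{e:D}
\end{gather}
Our main estimate reads as follows.

\begin{theorem}\label{t:energy}
Take $R=1$ if $d=3$ and $R=\eps^{-2}\log(1/\eps)$ if $d=2$, and let $\chi$ be given by \eqref{e:chi}. In the setting of Theorem~\ref{t:main}, we have
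\[
\sup_{t\ge0}H(t)+\int_0^\infty\cD(t)\,dt<\infty .
\]
\end{theorem}

The functional $H$ is a modulated energy of the kind used for semiclassical limits \cite{LZ}. Its cross term is a Morawetz functional \cite{Mor68,LS}, and its kinetic part is the quantity that appears in stationary radiation estimates \cite{IS}. The point is that $V$ is almost invariant under transport along $m$ combined with a phase rotation. The nonlinear terms in $H'$ therefore have the good sign up to small errors, whatever the size of $h$. We show this in \S\ref{s:energy}, and it settles the case $d=3$.

In the plane, the Morawetz identity contains a term $a^{-3}|h|^2$ of the wrong sign. We control it by the Coulomb repulsion of the emitted wave itself, which forces us to take $R\gg\eps^{-2}$. The field $m$ then differs from the velocity of the wave on a large disc, where $h$ and $W$ exchange mass. In \S\ref{s:plane} we bound this exchange by a normal form, in the sense of Shatah \cite{Sha}, and by local smoothing \cite{KPV}. The estimates are combined in \S\ref{s:stab}.

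\paragraph{Notation:} Constants $C$, and those implied by $\lesssim$, $\approx$, and $O(\cdot)$, depend only on $f$ and $d$. We write $B_\ell$ for the ball of radius $\ell$ about the origin and $\|\cdot\|_q$ for the norm of $L^q(\R^d)$. We fix a smooth $\zeta:\R^d\to[0,1]$ that equals one on $B_1$ and is supported in $B_2$, and put $\zeta_\ell(x)=\zeta(x/\ell)$. Throughout,
\[
b=(1+r^2)^{1/2},\qquad p=\frac{d-1}2,\qquad \delta=\frac1{10},\qquad U(x)=e^{ib}b^{-p}.
\]

\section{Hypotheses}\label{s:hyp}

Our first assumption says that the source is smooth and localized.

\begin{hypothesis}\label{h:f}
We have $f\in C_c^\infty(\R^d,\mathbb C)$. We fix $r_0\ge2$ with $\operatorname{supp}f\subset B_{r_0}$.
\end{hypothesis}

The outgoing solution of the linear equation has the classical expansion
\begin{equation}\label{e:linfar}
2(\Delta+1+i0)^{-1}f=U\big(c_d\hat f(\theta)+O(r^{-1})\big),\qquad \hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx,
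\end{equation}
with a constant $c_d\ne0$. The second assumption, which is used only for $d=2$, therefore says that the source radiates.

\begin{hypothesis}\label{h:rad}
The restriction of $\hat f$ to $S^1$ is not identically zero.
\end{hypothesis}

This restriction is real analytic, so it then has finitely many zeros.

We work with $v=e^{it/2}u$, which solves
\begin{equation}\label{e:v}
iv_t+\tfrac12(\Delta+1)v=|v|^2v+\eps f,\qquad v(0)=u_0.
\end{equation}
The standard subcritical local theory \cite[Chapters 4 and 5]{Caz} is unaffected by the smooth forcing. We have $\|v(t)\|_2\le\|u_0\|_2+\eps t\|f\|_2$, and the integral of $\frac12(|\nabla v|^2-|v|^2+|v|^4)+2\eps\Re(\bar fv)$ is conserved. Hence \eqref{e:v} has a unique solution in $C([0,\infty),H^1)$, and it depends continuously on $u_0$ on bounded time intervals. If $u_0\in H^2$, then $v\in C([0,\infty),H^2)\cap C^1([0,\infty),L^2)$.

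\section{Constructing the outgoing wave}\label{s:V}

We use the following mapping property of the resolvent.

\begin{lemma}[\cite{GHSZ}]\label{l:res}
For an integer $k\ge1$ and $l\in\R$, let $\mathcal H^{k,l}$ be the space of $w$ with $b^{l+|\alpha|}\partial^\alpha(e^{-ib}w)\in L^2(\R^d)$ for $|\alpha|\le k$. If $-\frac32<l<-\frac12$, then the outgoing resolvent $(\Delta+1+i0)^{-1}$ is bounded from $\mathcal H^{k,l+1}$ to $\mathcal H^{k,l}$.
\end{lemma}

This is \cite[Theorem 2.7]{GHSZ}, restated in \cite[\S2.2]{GHS}; see also \cite{Vasy}. Our $\mathcal H^{k,l}$ is the space $H_+^{0,l;k,0}$ of \cite{GHSZ}, because the outgoing module used there is generated by the identity and the operators $b(\partial_j-i\partial_jb)$.

Let $\cZ$ be the Hilbert space with norm given by
\[
\|y\|_\cZ^2=\sum_{|\alpha|\le6}\int b^{2|\alpha|-d-2\delta}|\partial^\alpha y|^2\,dx .
\]
By Lemma~\ref{l:res} with $k=6$ and $l=-\frac12-\delta$, the operator $\mathcal Tg=2U^{-1}(\Delta+1+i0)^{-1}(Ub^{-1}g)$ is bounded on $\cZ$. We apply the Sobolev and Moser inequalities on $B_1$ and on each dyadic shell, rescaled to unit size. This gives
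\begin{equation}\label{e:moser}
|\partial^\alpha y|\lesssim b^{\delta-|\alpha|}\|y\|_\cZ\quad(|\alpha|\le4),\qquad
\big\|\zeta_\ell b^{2-d}|y|^2y\big\|_\cZ\lesssim\|y\|_{L^\infty(B_{2\ell})}^2\|y\|_\cZ,
\end{equation}
uniformly in $\ell=1,2,4,\dots$.

\begin{proposition}\label{p:V}
For small $\eps$, equation \eqref{e:helm} has a smooth outgoing solution $V=\eps Uy$ that satisfies \eqref{e:far} and
\begin{gather}
|y|\lesssim1,\qquad |\partial^\alpha y|\lesssim b^{\delta-|\alpha|}\quad(1\le|\alpha|\le4),\label{e:y1}\\
\big|y_r+i|V|^2y\big|\lesssim b^{\delta-2},\qquad |y_r|\lesssim b^{1-d},\label{e:y2}\\
\big|\,|y(r\theta)|-|c_d\hat f(\theta)|\,\big|\lesssim\eps+r^{\delta-1}\quad(r\ge1).\label{e:y3}
\end{gather}
\end{proposition}

\begin{proof}
Set $g_0=bf/U$. It suffices to solve
\begin{equation}\label{e:fix}
y=\mathcal T\big(g_0+\eps^2b^{2-d}|y|^2y\big).
\end{equation}
Let $\mathcal B$ be the closed ball in $\cZ$ of radius $\|\mathcal Tg_0\|_\cZ+1$.

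\emph{An a priori bound.} We have $\nabla U=(i-p/b)(x/b)U$, and $U^{-1}(\Delta+1)U$ is a symbol of order $-2$. Hence, for $r\ge1$,
\[
\tfrac12U^{-1}(\Delta+1)(Uy)=iy_r+Py,\qquad P=\tfrac12\Delta+P_1\cdot\nabla+P_0,
\]
where $P_1$ and $P_0$ are symbols of order $-1$ and $-2$. Suppose that $y\in\mathcal B$ solves $\frac12(\Delta+1)(Uy)=\nu Uy+f$ for some real continuous function $\nu$. Then \eqref{e:moser} gives
\begin{equation}\label{e:ode}
y_r=-i\nu y+iPy,\qquad |Py|\lesssim r^{\delta-2},\qquad r\ge r_0 .
\end{equation}
Since $\nu$ is real, $|\partial_r|y||\lesssim r^{\delta-2}$ there. Thus $\|y\|_\infty\le M$ for a constant $M$ that does not depend on $\nu$.

\emph{Existence.} Put $\mu_\ell(y)=M^2/\max\{M^2,\|y\|^2_{L^\infty(B_{2\ell})}\}$ and consider the map
\[
y\longmapsto\mathcal T\big(g_0+\eps^2\mu_\ell(y)\zeta_\ell b^{2-d}|y|^2y\big).
\]
By \eqref{e:moser}, it sends $\mathcal B$ into itself for small $\eps$, uniformly in $\ell$. The weak topology on $\mathcal B$ is compact and metrizable. On bounded subsets of $\cZ$, weak convergence is equivalent to locally uniform convergence. The map is therefore weakly continuous, and the Schauder--Tychonoff theorem provides a fixed point $y_\ell$. The a priori bound gives $\|y_\ell\|_\infty\le M$, so $\mu_\ell(y_\ell)=1$. A weak limit point $y$ of $y_\ell$ as $\ell\to\infty$ solves \eqref{e:fix}. It is smooth by elliptic regularity, it satisfies \eqref{e:y1}, and $\|y-\mathcal Tg_0\|_\cZ\lesssim\eps^2$.

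\emph{Radial derivative.} Equation \eqref{e:ode} with $\nu=|V|^2$ gives the first bound in \eqref{e:y2}, and also the second when $d=2$. Let $d=3$. By \eqref{e:y1} and \eqref{e:ode}, the derivatives of $y_r$ of order $j\le2$ are $O(r^{2\delta-2-j})$. Integrating in $r$ shows that the first and second angular derivatives of $y$ are bounded. Writing $P$ in polar coordinates, we find $Py=O(r^{-2})$, and hence $y_r=O(r^{-2})$. In both dimensions, $V_r-iV=O(\eps r^{-p-1})$, so $V$ is outgoing.

\emph{Far field.} For $d=3$, the expansion \eqref{e:far} follows by integrating $y_r$. In both dimensions, $|y(r\theta)|=A_*(\theta)+O(r^{\delta-1})$ for a continuous function $A_*$. For $d=2$, it follows from \eqref{e:y2} that
\[
\partial_r\big(y\,e^{i\eps^2A_*^2\log r}\big)=O(r^{\delta-2}),
\]
which gives \eqref{e:far} with $|A|=A_*$. Finally, $|y-\mathcal Tg_0|\lesssim\eps^2b^\delta$. Evaluating this at $r=\eps^{-2}$ and using \eqref{e:linfar} yields $|A_*-|c_d\hat f||\lesssim\eps^{2-2\delta}$. This proves \eqref{e:y3}.
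\end{proof}

\section{Constructing the relative energy}\label{s:energy}

In this section and the next we assume $u_0\in H^2$, which justifies all differentiations and integrations by parts. The assumption is removed in \S\ref{s:stab}.

\subsection{The comparison function}

Fix a smooth nonincreasing function $\chi_0$ with $\chi_0=1$ on $(-\infty,0]$ and $\chi_0=0$ on $[1,\infty)$. We set
\begin{equation}\label{e:chi}
s=t+r_0,\qquad \chi(x,t)=\chi_0\Big(\frac{r-s}{\sqrt s}\Big),\qquad W=\chi V .
\end{equation}
The front occupies the shell $\Sigma_t=\{s\le r\le s+\sqrt s\}$, which has volume $\approx s^{2p+1/2}$. Each spatial derivative of $\chi$ gains a factor $s^{-1/2}$. With $z=(r-s)/\sqrt s$, we also have
\begin{equation}\label{e:transport}
\chi_t+\chi_r=-\frac{z\chi_0'(z)}{2s}.
\end{equation}
The perturbation $h=v-W$ satisfies
\begin{equation}\label{e:h}
ih_t+\tfrac12(\Delta+1)h=N+\rho,\qquad N=|W|^2h+n(W+h),
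\end{equation}
where, by \eqref{e:helm} and $\chi f=f$,
\begin{equation}\label{e:rho}
\rho=(\chi^3-\chi)|V|^2V-i(\chi_t+\chi_r)V-\chi_r(V_r-iV)-\tfrac12(\Delta\chi)V .
\end{equation}

\subsection{The energy identity}

We regard $G$ as a function of $(W,h)\in\mathbb C^2$. Its real directional derivatives are
\begin{equation}\label{e:dG}
G_h[k]=2\Re(\bar Nk),\qquad G_W[Z]=2|h|^2\Re(\bar WZ)+2n\Re(\bar Zh).
\end{equation}
Since $G$ is homogeneous of degree four and invariant under a common phase rotation,
\begin{equation}\label{e:euler}
G_h[h]+G_W[W]=4G,\qquad G_h[ih]+G_W[iW]=0 .
\end{equation}
From $n=|h|^2+2\Re(\bar Wh)$ we obtain
\begin{equation}\label{e:Gb}
G\approx|W|^2|h|^2+|h|^4,\qquad |N|\lesssim(|W|+|h|)G^{1/2},\qquad |G_W[Z]|\lesssim|Z||h|G^{1/2}.
\end{equation}
Let $\cM=m\cdot\nabla+\frac12\dv m$, which is skew-symmetric, and put $\kappa=R^2/a^3$. The matrix $\nabla m$ has the eigenvalue $\kappa$ in the radial direction and the eigenvalue $1/a\ge\kappa$ in the angular directions. Writing $\nabla_\perp$ for the angular part of the gradient, we set
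\[
K=\sum_{j,k}\partial_jm_k\Re(\partial_j\bar h\,\partial_kh)=\kappa|h_r|^2+\frac1a|\nabla_\perp h|^2\ge\kappa|\nabla h|^2 .
\]

\begin{lemma}\label{l:id}
We have
\[
H'+\int\Big(K-\tfrac14(\Delta\dv m)|h|^2+(\dv m)G\Big)=\int G_W[W_t+\cM W-iW]+E_\rho,
\]
where
\[
E_\rho=\Im\int\Big(\overline{(\nabla-im)h}\cdot(\nabla-im)\rho+\frac{R^2}{a^2}\bar h\rho+2\bar N\rho\Big).
\]
\end{lemma}

\begin{proof}
The term $-i\rho$ in $h_t$ contributes exactly $E_\rho$, so we omit it from the calculation. Since $|m|^2+R^2/a^2=1$, we can write $H=H_1+H_2-H_3$ with
\[
H_1=\int\Big(\tfrac12|\nabla h|^2-\tfrac12|h|^2+G\Big),\qquad H_2=\int|h|^2,\qquad H_3=\Im\int\bar h\,\cM h .
\]
The functional $H_1$ is the Hamiltonian of \eqref{e:h}, so $H_1'=\int G_W[W_t]$. By \eqref{e:dG} and \eqref{e:euler},
\begin{equation}\label{e:mass}
H_2'=2\Im\int\bar hN=\int G_h[ih]=-\int G_W[iW].
\end{equation}
Skew-symmetry of $\cM$ gives
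\[
H_3'=2\Im\int\bar h_t\,\cM h=\Re\int\nabla\bar h\cdot\nabla\cM h+\int G_h[\cM h].
\]
The first term on the right equals $\int(K-\frac14(\Delta\dv m)|h|^2)$ after an integration by parts. For the second, the chain rule and \eqref{e:euler} yield
\[
G_h[\cM h]=m\cdot\nabla G+2(\dv m)G-G_W[\cM W],
\]
whose integral is $\int((\dv m)G-G_W[\cM W])$. Adding the three contributions proves the lemma.
\end{proof}

\subsection{Estimates at the front}

The errors created in $\Sigma_t$ turn out to be integrable in time. Define
\begin{equation}\label{e:gamma}
\gamma(t)=\eps\Big(s^{-9/8}+\frac{R}{R+s}s^{-3/4}\Big),\qquad\text{so that}\qquad\int_0^\infty\gamma\,dt\lesssim\eps R^{1/4}.
\end{equation}

\begin{proposition}\label{p:ineq}
Let $Z_0=\cM V-iV$. Uniformly in $R\ge1$,
\begin{equation}\label{e:ineq}
H'+\int\Big(K-\tfrac14(\Delta\dv m)|h|^2+(\dv m)G\Big)\le\int G_W[\chi Z_0]+C\gamma\,(H^{1/2}+H).
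\end{equation}
\end{proposition}

\begin{proof}
The residual $\rho$ is supported in $\Sigma_t$. By \eqref{e:y1}, \eqref{e:y2}, \eqref{e:transport}, and \eqref{e:rho}, it has the form $\rho=\eps e^{ib}\tilde\rho$ with $|\tilde\rho|\lesssim s^{-p-1}$ and $|\nabla\tilde\rho|\lesssim s^{-p-3/2}$. As $p\ge\frac12$, we conclude that
\begin{equation}\label{e:rhob}
\|\rho\|_2\lesssim\eps s^{-3/4},\qquad\|\rho\|_4\lesssim\eps s^{-9/8},\qquad\|V\|_{L^4(\Sigma_t)}\lesssim\eps s^{-1/8}.
\end{equation}
Moreover $|\nabla b-m|\le1-b/a\le R/a$, so that
\[
\|(\nabla-im)\rho\|_2+\|(R/a)\rho\|_2\lesssim\eps s^{-5/4}+\frac{\eps R}{R+s}s^{-3/4}\le\gamma .
\]
By \eqref{e:Gb}, we have $\|h\|_4\lesssim H^{1/4}$ and
\[
\int|N||\rho|\lesssim H^{1/2}\big(\|V\|_{L^4(\Sigma_t)}+\|h\|_4\big)\|\rho\|_4 .
\]
Hence $|E_\rho|\lesssim\gamma(H^{1/2}+H^{3/4})$.

Next, $W_t+\cM W-iW=\chi Z_0+Z_1$ with $Z_1=(\chi_t+|m|\chi_r)V$. Since $1-|m|\le R^2/a^2$, equation \eqref{e:transport} gives $|Z_1|\lesssim(s^{-1}|V|+\eps s^{-1}R^2/a^2)\mathbf 1_{\Sigma_t}$. Therefore
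\[
\int|G_W[Z_1]|\lesssim s^{-1}\|V\|_{L^4(\Sigma_t)}\|h\|_4H^{1/2}+\frac{\eps R}{s(R+s)}\|(R/a)h\|_2H^{1/2}\lesssim\gamma(H^{3/4}+H).
\]
Since $H^{3/4}\le H^{1/2}+H$, the claim follows from Lemma~\ref{l:id}.
\end{proof}

\section{Dissipation bounds in the plane}\label{s:plane}

In this section, $d=2$, Hypothesis~\ref{h:rad} holds, and $\eps$ is small. We set
\[
\lambda=\log(1/\eps),\qquad R=\lambda\eps^{-2},\qquad L=\lambda^2R,
\]
and write $X\lessapprox Y$ if $X\le C\lambda^CY$. The mismatch between $m$ and the velocity of the wave is measured by
\begin{equation}\label{e:beta}
\beta=1-\frac ba=\frac{R^2-1}{a(a+b)}\approx\frac{R^2}{a^2},\qquad\text{which satisfies}\qquad|\partial^\alpha\beta|\lesssim\frac\beta a\quad(1\le|\alpha|\le3).
\end{equation}

\subsection{Coercivity}

We first record what $H$ and $\cD$ control.

\begin{lemma}\label{l:local}
We have
\begin{gather}
\|h\|_{H^1(B_{2L})}^2\lessapprox H,\qquad\int_{B_{2L}}\big(|\nabla h|^2+R^{-2}|h|^2+G\big)\lessapprox\eps^{-2}\cD,\label{e:loc}\\
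\|h\|_{L^4(B_{2L})}^4\lessapprox\eps^{-2}H\cD,\label{e:L4}\\
\int a^{-1}b^{-2}|h|^2\lessapprox\cD .\label{e:hardy}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{e:loc} hold because $R\le a\lesssim\lambda^2R$ on $B_{2L}$. They imply \eqref{e:L4} by Ladyzhenskaya's inequality $\|h\|_{L^4}^4\lesssim\|h\|_{L^2}^2(\|\nabla h\|_{L^2}^2+L^{-2}\|h\|_{L^2}^2)$ on this disc.

For \eqref{e:hardy}, let $g=\zeta_Rh$. Since $b^{-2}=\dv(xr^{-2}\log b)$, an integration by parts gives $\|g/b\|_2^2\lesssim\lambda\|g/b\|_2\|\nabla g\|_2$. Hence $\int_{B_R}b^{-2}|h|^2\lessapprox R\cD$. Outside $B_R$, we have $a^{-1}b^{-2}\lesssim a^{-3}$.
\end{proof}

In the plane, $\dv m=1/a+\kappa$ and $|\Delta\dv m|\lesssim a^{-3}$. The next lemma absorbs the corresponding term in \eqref{e:ineq}. It is the only step in the proof of Theorem~\ref{t:main} that uses Hypothesis~\ref{h:rad}. Set
\[
\cD_0=\int\Big(K+\frac G{2a}\Big),\qquad I=\int a^{-3}|h|^2 .
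\]

\begin{lemma}\label{l:poincare}
For each $\eta>0$ and all sufficiently small $\eps$, we have $I\le C\eta\cD_0+C\gamma H^{1/2}$, where $C$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the region $r\ge s$ contributes at most
\[
C(R+s)^{-2}\|h\|_4^2\lesssim R^{-7/8}s^{-9/8}H^{1/2}\le\gamma H^{1/2}.
\]
If $s\le R$, the same bound holds for the whole plane. We may thus assume that $s\ge R$ and restrict to $r\le s$, where $W=V$.

Since $\hat f$ has finitely many zeros on $S^1$, the measure of $\Omega_\tau=\{\theta:|c_2\hat f(\theta)|<2\tau\}$ tends to zero with $\tau$. For $g\in H^1(S^1)$, we have $\int_{\Omega_\tau}|g|^2\lesssim|\Omega_\tau|\int_{S^1}(|g|^2+|g'|^2)$. We can therefore fix $\tau>0$ so that
\[
\int_{S^1}|g|^2\le\eta\int_{S^1}|g'|^2+2\int_{S^1\setminus\Omega_\tau}|g|^2 .
\]
By \eqref{e:y3}, there is an $r_1=r_1(\eta)$ such that $|y|\ge\tau$ for $\theta\notin\Omega_\tau$, $r\ge r_1$, and small $\eps$. At such points, $|h|^2\le\tau^{-2}\eps^{-2}bG$. We apply the circle inequality for each $r\in[r_1,s]$ and use $r^2a^{-3}\le a^{-1}$ and $ba^{-3}\le(Ra)^{-1}$. This gives
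\[
\int_{r_1\le r\le s}a^{-3}|h|^2\le\Big(\eta+\frac4{\tau^2\eps^2R}\Big)\cD_0\le2\eta\cD_0
\]
for small $\eps$, because $\eps^2R=\lambda\to\infty$.

Finally, $2r_1\le R$ for small $\eps$, so Poincar\'e's inequality on $B_{2r_1}$ gives
\[
\int_{B_{r_1}}a^{-3}|h|^2\lesssim\frac{r_1^2}{R^3}\int_{B_{2r_1}}|\nabla h|^2+\int_{r_1\le r\le2r_1}a^{-3}|h|^2\lesssim\Big(\frac{r_1^2}{R^2}+\eta\Big)\cD_0 .
\]
Since $r_1^2/R^2\le\eta$ for small $\eps$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:coercive}
We have $H'+\frac15\cD\le\cC_2+\cC_3+C\gamma(H^{1/2}+H)$, where
\[
\cC_2=-2\Im\int\beta\,\bar W^2h^2,\qquad\cC_3=-2\Im\int\beta\,\bar W|h|^2h .
\]
\end{lemma}

\begin{proof}
From $m\cdot\nabla U=(i-\frac1{2b})(\frac ba-\frac1{ab})U$, we compute
\[
Z_0=\Big(-i\beta+\frac\kappa2-\frac i{ab}+\frac1{2ab^2}\Big)V+\frac{\eps r}aUy_r .
\]
By \eqref{e:y2} and $r|V|^2\lesssim\eps^2$, it follows that
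\[
\chi Z_0=-i\beta W+\frac\kappa2W+Z_2,\qquad|Z_2|\lesssim\frac{\eps^2|W|}a+\frac\eps{ab}.
\]
We insert the three terms into \eqref{e:ineq}. By \eqref{e:dG}, the first gives
\[
\int G_W[-i\beta W]=-2\int\beta n\Im(\bar Wh)=\cC_2+\cC_3 .
\]
For the second, note that $G_W[W]=2G-n|h|^2$ and $n|h|^2\ge-|W|^2|h|^2\ge-G$. Hence
\[
(\dv m)G-\frac\kappa2G_W[W]=\frac Ga+\frac\kappa2n|h|^2\ge\frac G{2a}.
\]
The third satisfies $\int|G_W[Z_2]|\lessapprox\eps\cD$ by \eqref{e:Gb} and \eqref{e:hardy}. Thus
\[
H'+\cD_0\le CI+\cC_2+\cC_3+C\lambda^C\eps\cD+C\gamma(H^{1/2}+H).
\]
Since $\cD\le2\cD_0+I$, we have $\cD_0-CI\ge\frac14\cD+\frac12\cD_0-(C+\frac14)I$. Lemma~\ref{l:poincare} with a small fixed $\eta$ completes the proof.
\end{proof}

\subsection{Estimates on $\cC_3$ and $\cC_2$}

The terms $\cC_2$ and $\cC_3$ describe the exchange of mass between $h$ and the wave. They are too large to be estimated by absolute values. Using the oscillation of $W$, we will bound them in terms of $\cD$ and
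\[
\cX=\int_{B_L}b^{-1}|\nabla h|^2 .
\]

\begin{lemma}\label{l:C3}
We have $|\cC_3|\le C\lambda^{-1/2}\cD+C\lambda^C(H\cD)^{1/2}(\cX+\cD)^{1/2}$.
\end{lemma}

\begin{proof}
The vector field $Y(x)=x\int_0^1W(\tau x)\,\tau\,d\tau$ satisfies $\dv Y=W$. Since $r\,dr=b\,db$, we have along each ray
\[
r|Y|=\eps\Big|\int_1^be^{ib'}(b')^{1/2}\chi y\,db'\Big|\lesssim\eps b^{1/2}.
\]
Here we integrated by parts once and used $|y_r|\lesssim1/b$ and the monotonicity of $\chi$. As $|Y|\lesssim\eps$ on $B_1$, we get $|Y|\lesssim\eps b^{-1/2}$ everywhere. Integrating by parts in $\cC_3$ and using \eqref{e:beta}, we obtain
\[
|\cC_3|\lesssim\eps\int\beta b^{-1/2}|h|^2\Big(|\nabla h|+\frac{|h|}a\Big).
\]
Outside $B_L$, we have $b\approx a$ and $\beta^2\lesssim\kappa R^2/L$. By the Cauchy--Schwarz inequality, this region contributes at most $C\eps RL^{-1/2}\cD=C\lambda^{-1/2}\cD$. The disc $B_L$ contributes at most
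\[
C\eps\|h\|_{L^4(B_L)}^2\Big(\cX+R^{-2}\int_{B_L}b^{-1}|h|^2\Big)^{1/2}.
\]
On $B_L$ we have $R^{-2}b^{-1}\lessapprox a^{-1}b^{-2}$, so \eqref{e:L4} and \eqref{e:hardy} give the claim.
\end{proof}

For $\cC_2$, oscillation in space is not enough, and we correct the energy instead. Let
\[
Q=\beta W^2,\qquad\Phi=(1+\tfrac12\Delta)Q,\qquad\Psi=(1+\tfrac14\Delta)Q,\qquad J=\Re\int\bar\Phi h^2 .
\]
These functions are related by $(1+\frac12\Delta)\Phi=Q+\Delta\Psi$. The remainder $\Delta\Psi$ is harmless because the symbol of $\Delta(1+\frac14\Delta)$ vanishes both at wavenumber zero and at wavenumber two, where $W^2$ is concentrated.

\begin{lemma}\label{l:C2}
We have $|J|\lesssim\eps^2H$ and
\[
|\cC_2-2J'|\le C\gamma(H^{1/2}+H)+C\lambda^C\big(\eps\cD^{1/2}(\cX+\cD)^{1/2}+\eps^2\cX+H\cD\big).
\]
\end{lemma}

\begin{proof}
Write $Q=\eps^2e^{2ib}q$ with $q=\beta\chi^2y^2/b$. By \eqref{e:y1}, \eqref{e:chi}, and \eqref{e:beta}, we have $|q|\lesssim\beta/b$ and $|\partial^\alpha q|\lesssim\beta b^{-3/2}$ for $1\le|\alpha|\le3$. Since
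\[
\Psi=\eps^2e^{2ib}\Big(b^{-2}q+\tfrac i2(\Delta b)q+i\nabla b\cdot\nabla q+\tfrac14\Delta q\Big),
\]
we obtain
\begin{equation}\label{e:Phi}
|\Phi|\lesssim\eps^2\beta b^{-1},\qquad|\nabla\Psi|\lesssim\eps^2\beta b^{-3/2},\qquad|\Phi_t|\lesssim\eps^2\beta s^{-3/2}.
\end{equation}
The last bound holds because $\Phi$ depends on $t$ only through $\chi$. The first gives $|J|\lesssim\eps^2H$.

Equation \eqref{e:h} implies $(h^2)_t=i(1+\frac12\Delta)(h^2)-i\nabla h\cdot\nabla h-2ih(N+\rho)$. Therefore
\begin{equation}\label{e:J}
J'-\tfrac12\cC_2=\Re\int\bar\Phi_th^2+2\Im\int h\,\nabla\bar\Psi\cdot\nabla h+\Im\int\bar\Phi\,\nabla h\cdot\nabla h+2\Im\int\bar\Phi h(N+\rho).
\end{equation}
By \eqref{e:Phi} and \eqref{e:rhob}, the terms containing $\Phi_t$ and $\rho$ are bounded by $C\gamma H$ and $C\gamma H^{1/2}$. For the others, we use
\begin{equation}\label{e:two}
\int\beta b^{-2}|h|^2\lessapprox\eps^{-2}\cD,\qquad\int\beta b^{-1}|\nabla h|^2\lesssim\cX+\cD .
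\end{equation}
The first of these follows from $\beta\le R/a$ and \eqref{e:hardy}, and the second from $\beta/b\lesssim\kappa$ outside $B_L$. Consequently,
\[
\int|\nabla\Psi||h||\nabla h|\lessapprox\eps\cD^{1/2}(\cX+\cD)^{1/2},\qquad\int|\Phi||\nabla h|^2\lesssim\eps^2(\cX+\cD).
\]
Finally, $|h||N|\lesssim\eps^2b^{-1}|h|^2+|h|^4$, so \eqref{e:L4} and \eqref{e:two} give
\[
\int|\Phi||h||N|\lesssim\eps^4\int\beta b^{-2}|h|^2+\eps^2\int_{B_L}|h|^4+\eps^2\int_{r\ge L}\frac{|h|^4}a\lessapprox(\eps^2+H)\cD .
\]
Substituting these bounds into \eqref{e:J} proves the lemma.
\end{proof}

\subsection{Local smoothing}

The bound $\cX\lessapprox\eps^{-2}\cD$ from \eqref{e:loc} is too weak for our purposes. It improves after integration in time, because waves with nonzero wavenumber do not stay near the origin. We start with a linear estimate.

\begin{lemma}\label{l:smooth}
Suppose that $ig_t+\frac12(\Delta+1)g=F_1+F_2$ on $\R^2\times[0,T]$, where $g\in C([0,T],H^1)$ and $F_1(\cdot,t)$ is supported in $B_{2L}$. Then, uniformly in $T$,
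\[
\int_0^T\!\!\int_{B_L}b^{-1}|\nabla g|^2\lesssim(\log L)^2\Big(\|g(0)\|_{H^1}^2+\int_0^T\big(\|b^{1/2}F_1\|_2^2+\|F_2\|_{W^{1,1}}^2\big)dt\Big).
\]
\end{lemma}

\begin{proof}
We treat the three inputs separately. For the free evolution of $g(0)$, the one-dimensional smoothing estimate \cite{KPV} and unitarity in $x_2$ give
\[
\sup_{x_1}\iint|\partial_1g|^2\,dx_2\,dt\lesssim\big\||\partial_1|^{1/2}g(0)\big\|_2^2 .
\]
We integrate against $(1+x_1^2)^{-1/2}\ge b^{-1}$ over $|x_1|\le L$, and argue in the same way for $\partial_2g$.

For the forced parts, extend $F_j$ by zero and take the transform $\int_0^\infty e^{i\tau t}(\cdot)\,dt$ with $\Im\tau>0$. The equation becomes $(\Delta+k^2)\tilde g=2\tilde F_j$ with $k^2=1+2\tau$ and $\Im k>0$. By Plancherel's theorem and the limit $\Im\tau\to0$, it suffices to show that $w=(\Delta+k^2)^{-1}F$ satisfies, uniformly in $k$,
\begin{equation}\label{e:resolv}
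\|b^{-1/2}\nabla w\|_{L^2(B_L)}\lesssim\log L\times
\begin{cases}\|b^{1/2}F\|_2&\text{if }\operatorname{supp}F\subset B_{2L},\\ \|F\|_{W^{1,1}}&\text{in general}.\end{cases}
\end{equation}

After a Fourier transform in $x_2$, the map $F\mapsto\partial_1w$ is convolution in $x_1$ with $\frac12\operatorname{sgn}(x_1)e^{i\mu|x_1|}$, where $\mu^2=k^2-\xi_2^2$ and $\Im\mu>0$. This kernel is bounded. If $F$ is supported in $B_{2L}$, we get
\[
\sup_{x_1}\|\partial_1w(x_1,\cdot)\|_{L^2}\le\int\|F(x_1,\cdot)\|_{L^2}\,dx_1\lesssim(\log L)^{1/2}\|b^{1/2}F\|_2 .
\]
Integrating in $x_1$ as before, and exchanging the coordinates, gives the first bound in \eqref{e:resolv}.

For the second, write $w=\Gamma*F$ with $\Gamma=-\frac i4H_0^{(1)}(kr)$. The standard bounds for Hankel functions in the upper half-plane give $|\Gamma|\lesssim(|k|r)^{-1/2}$ and $|\nabla\Gamma|\lesssim r^{-1}+(|k|/r)^{1/2}$. We put the derivative on $F$ if $|k|\ge1$ and on $\Gamma$ otherwise. In both cases,
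\[
|\nabla w|\lesssim r^{-1/2}*(|F|+|\nabla F|)+(r^{-1}\mathbf 1_{B_1})*|F| .
\]
The first term is controlled by Minkowski's inequality, since $\int_{B_L}b^{-1}|x-x'|^{-1}dx\lesssim\log L$ uniformly in $x'$. The second has $L^2$ norm at most $C\|F\|_2\lesssim\|F\|_{W^{1,1}}$.
\end{proof}

\begin{lemma}\label{l:X}
If $\|u_0\|_{H^1}\le\eps^{2/5}$ and $H\le\eps^{3/4}$ on $[0,T]$, then
\[
\int_0^T\cX\,dt\lessapprox\eps^{4/5}+\eps^{-1/2}\int_0^T\cD\,dt .
\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{l:smooth} to $g=\zeta_Lh$, with
\[
F_1=\nabla\zeta_L\cdot\nabla h+\tfrac12(\Delta\zeta_L)h+\zeta_L(N-|h|^2h)+\zeta_L\rho,\qquad F_2=\zeta_L|h|^2h .
\]
Since $\|W(0)\|_{H^1}\lesssim\eps$, we have $\|g(0)\|_{H^1}^2\lesssim\eps^{4/5}$. Next, $|N-|h|^2h|\lesssim|W|G^{1/2}\lesssim\eps b^{-1/2}G^{1/2}$. Together with \eqref{e:rhob}, this yields
\[
\|b^{1/2}F_1\|_2^2\lesssim\int_{B_{2L}}\Big(\frac{|\nabla h|^2}L+\frac{|h|^2}{L^3}+\eps^2G\Big)+\eps^2s^{-1/2}\mathbf 1_{\{s\le2L\}} .
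\]
The integral is $\lessapprox\cD$ by \eqref{e:loc}. The last term has time integral $O(\eps^2L^{1/2})\lessapprox\eps$. Finally, \eqref{e:loc} and \eqref{e:L4} give
\[
\|F_2\|_{W^{1,1}}^2\lesssim\|h\|_{L^4(B_{2L})}^4\|h\|_{H^1(B_{2L})}^2\lessapprox\eps^{-2}H^2\cD\le\eps^{-1/2}\cD .\qedhere
\]
\end{proof}

\section{Nonlinear stability}\label{s:stab}

\subsection{Closing the energy estimate}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
The bounds below depend on $u_0$ only through its $H^1$ norm. By mollification and continuous dependence, we may therefore assume that $u_0\in H^2$.

\paragraph{The case $d=3$:} Here $R=1$ and $a=b$, so that
\[
\kappa=b^{-3},\qquad\dv m=2b^{-1}+b^{-3},\qquad\Delta\dv m=-15b^{-7}.
\]
Integrating $\dv(xb^{-5})=-2b^{-5}+5b^{-7}$ against $|h|^2$ gives the Hardy inequality
\[
\int b^{-5}|h|^2\le\int\big(5b^{-7}|h|^2+b^{-3}|\nabla h|^2\big).
\]
The integral on the left of \eqref{e:ineq} is thus at least $c\cD$ for an absolute constant $c>0$. On the other hand,
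\[
Z_0=\eps U\Big(\Big(-\frac i{b^2}+\frac3{2b^3}\Big)y+\frac rby_r\Big)=O(\eps b^{-3})
\]
by \eqref{e:y2}. Hence $\int|G_W[\chi Z_0]|\lesssim\eps\int b^{-3}|h|G^{1/2}\le\eps\cD$. For small $\eps$, independently of $u_0$, we arrive at
\[
H'+\tfrac c2\cD\le C\gamma(1+H).
\]
The theorem follows from \eqref{e:gamma} and Gronwall's inequality.

\paragraph{The case $d=2$:} We have $H(0)\lesssim\eps^{4/5}$. Suppose that $H\le\eps^{3/4}$ on $[0,T]$, and set $H_*=\sup_{[0,T]}H$ and $S=\int_0^T\cD\,dt$. Lemmas~\ref{l:coercive}, \ref{l:C3}, and~\ref{l:C2} and Young's inequality give, for small $\eps$,
\[
(H-2J)'+\tfrac18\cD\le C\gamma H^{1/2}+C\lambda^C\eps^{3/4}\cX .
\]
We integrate in time and use $|J|\lesssim\eps^2H$, \eqref{e:gamma}, and Lemma~\ref{l:X}. The result is
\[
H_*+S\lesssim\eps^{4/5}+\lambda^{1/4}\eps^{1/2}H_*^{1/2}+\lambda^C\eps^{1/4}S .
\]
For small $\eps$, this implies $H_*+S\le C\eps^{4/5}\le\frac12\eps^{3/4}$, with constants that do not depend on $T$. Since $H$ is continuous, the bound holds for every $T$.
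\end{proof}

\subsection{Convergence to the outgoing wave}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The statements about $V$ are contained in Proposition~\ref{p:V}. Fix $\ell\ge1$. On $B_{2\ell}$, we have $h=v-V$ for $t\ge2\ell$. Theorem~\ref{t:energy} shows that $\|v(t)-V\|_{H^1(B_{2\ell})}$ is bounded and square integrable in time. This is the second claim in \eqref{e:lap}. By \eqref{e:v}, the derivative $v_t$ is then bounded in $H^{-1}(B_{2\ell})$. The function $t\mapsto\|\zeta_\ell(v(t)-V)\|_2^2$ is therefore Lipschitz continuous as well as integrable, so it tends to zero. Interpolation with the $H^1$ bound gives the first claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:global}]
We use the mass identity \eqref{e:mass}, now including the residual. It remains valid for $H^1$ solutions. The function $G_W[iW]$ is $O(G)$ and vanishes for $r\ge2s$. Hence, by \eqref{e:rhob},
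\[
\frac d{dt}\|h\|_2^2\lesssim(R+s)\cD+\eps s^{-3/4}\|h\|_2 .
\]
Since $\cD$ is integrable, dominated convergence gives $\int_0^T(R+s)\cD\,dt=o(T)$. Thus $M_T=\sup_{t\le T}\|h(t)\|_2$ satisfies $M_T^2\le o(T)+CT^{1/4}M_T$, and so $M_T^2=o(T)$. Finally, $\|W-\mathbf 1_{\{r\le t\}}V\|_2^2\lesssim\sqrt s$, while \eqref{e:far} shows that $\|\mathbf 1_{\{r\le t\}}V\|_2^2=\eps^2t\int|A|^2d\theta+o(t)$. Both assertions follow.
\end{proof}

\section{Discussion and open problems}

We close with the questions that our argument leaves open.

In the plane, we treat only small initial data. Lemma~\ref{l:coercive} holds for data of any size, and smallness is needed only to absorb $\cC_2$ and $\cC_3$. We do not know whether the planar outgoing wave attracts all of $H^1$. Planar sources that violate Hypothesis~\ref{h:rad} are not covered either, since the repulsion used in Lemma~\ref{l:poincare} then vanishes at leading order.

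The source has to be weak in both dimensions. For strong sources, we do not know whether a steady outflow is still selected. Lemma~\ref{l:id} requires no smallness, and it may give stability criteria for a given large wave if the field $m$ is adapted to its velocity.

The defocusing sign is essential to our proof. For the focusing equation in the plane, the emitted wave creates an attractive Coulomb potential, whose bound states might be amplified by the wave. This suggests that the principle could fail for arbitrarily weak sources, but we have no proof.

Finally, we obtain square integrability in time but no pointwise rate, and we do not resolve the front. Formally, the planar front is governed along each ray by $iz_t+\frac12z_{\xi\xi}=t^{-1}|z|^2z$, where $\xi=r-t$, with step-like data. It would be interesting to prove that it approaches a self-similar solution of this equation.

\end{document}
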